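\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\renewcommand{\k}{\mathrm{k}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
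\newcommand{\ft}{\mathfrak{t}}
\newcommand{\aff}{\mathrm{aff}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rk}{rk}

\title[Maximal algebraic subgroups of Cremona groups]{Maximal algebraic subgroups of Cremona groups in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which non-reductive algebraic subgroups of the Cremona group $\Bir(\P^n)$ are maximal, for every $n$, in characteristic zero. They are the groups of pseudo-automorphisms of rational homogeneous varieties on which all regular functions are constant. For connected groups, maximality amounts to a condition on vector fields, and this criterion holds in $\Bir(X)$ for any variety $X$. On the reductive side, we show that every non-trivial connected semisimple group $G$ is a maximal connected algebraic subgroup of $\Bir(\P^n)$ for all $n>\dim G$, in infinitely many non-conjugate ways.
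\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Aim and scope}
The base field $\k$ is algebraically closed of characteristic zero. Our subject is the problem, going back to Enriques and Fano, of finding the maximal connected algebraic subgroups of the Cremona group $\Bir(\P^n)$. Our goal is to treat all $n$ at once.

Enriques solved the problem for $n=2$, and Umemura for $n=3$ and $\k=\C$ (see \cite{Ume85} and the references there). Demazure \cite{Dem70} studied, for all $n$, the subgroups that contain a torus of dimension $n$. Blanc, Fanelli and Terpereau \cite{BFT} recovered most of Umemura's list with the minimal model program. They let the group act on a Mori fibre space and prove its maximality by finding all equivariant Sarkisov links. This requires detailed knowledge of extremal contractions, and already in dimension three it leaves most singular Fano varieties aside. For $n\ge4$ the literature offers reduction steps \cite{BF}, families of examples \cite{FZ25}, and the fact that some connected algebraic subgroups lie in no maximal one \cite{FFZ,Kol24}.

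We replace the projective model by the open orbit, and use neither the minimal model program nor any classification. There are three steps.
\begin{enumerate}
\item A maximal subgroup with non-trivial unipotent radical has a dense orbit, and all regular functions on this orbit are constant.
\item On such an orbit, every homogeneous vector bundle has a finite-dimensional space of sections.
\item Applied to the powers of the anticanonical bundle, this finiteness gives a canonical completion of the orbit, on which all its vector fields integrate to an algebraic group.
\end{enumerate}
This settles the non-reductive case. A torus in $\Bir(\P^n)$ has dimension at most $n$, so for each $n$ only finitely many isomorphism types of connected groups are left over.

We do not classify the embeddings of these remaining groups. We show instead that every semisimple group occurs, and that the conjugacy classes record the birational type of arbitrary non-uniruled varieties.

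\subsection{Statement of the main results}
We write $R_u(G)$ for the largest connected normal unipotent subgroup of an algebraic group $G$. A variety $X$ is \emph{homogeneous} if a connected algebraic group acts transitively on it, and \emph{anti-affine} if $\O(X)=\k$. A \emph{pseudo-isomorphism} is a birational map that is an isomorphism in codimension one, and $\PsAut(X)$ is the group of pseudo-automorphisms of $X$.

\begin{theoremA}\label{thA} \emph{(proved in \S\ref{ss:proofA})}
Let $G$ be a connected algebraic group acting faithfully on a normal variety $X$, with $R_u(G)\ne1$. The following are equivalent.
\begin{enumerate}
\item\label{A1} $G$ is a maximal connected algebraic subgroup of $\Bir(X)$.
\item\label{A2} Every rational vector field on $X$ that has poles only along $G$-stable divisors belongs to $\Lie G$.
\item\label{A3} $G$ has a dense orbit $X_0$, and $H^0(X_0,T_{X_0})=\Lie G$.
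\end{enumerate}
If these conditions hold, then $X_0$ is anti-affine.
\end{theoremA}

If $X_0=G/H$, condition \eqref{A3} reads $\Ind_H^G(\fg/\fh)=\fg$, where $\fg=\Lie G$ and $\fh=\Lie H$. Maximality thus becomes a question of representation theory. The next result attaches a maximal subgroup to every anti-affine orbit.

\begin{theoremA}\label{thB} \emph{(proved in \S\ref{ss:proofB})}
Let $G$ be a connected algebraic group acting faithfully and transitively on an anti-affine variety $X$.
\begin{enumerate}
\item\label{B1} Among the connected algebraic subgroups of $\Bir(X)$ containing $G$ there is a largest one, $\hat G$. Its Lie algebra is $H^0(X,T_X)$.
\item\label{B2} Assume that $G$ is linear. For some $m\ge1$ the linear system $\lvert-mK_X\rvert$ is finite-dimensional and embeds $X$ in a projective space, and $\PsAut(X)$ is the group of projective transformations preserving the closure of $X$. This algebraic group has neutral component $\hat G$, equals the normaliser of $\hat G$ in $\Bir(X)$, and contains every algebraic subgroup of $\Bir(X)$ containing $G$.
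\end{enumerate}
\end{theoremA}

If $X$ is rationally connected, all algebraic subgroups of $\Bir(X)$ are linear \cite[Proposition~B]{BFT}. We then get the following classification, which also covers disconnected groups.

\begin{corollaryA}\label{corC}
Let $X$ be a rationally connected variety, for instance $\P^n$. Let $\mathcal H$ be the set of pseudo-isomorphism classes of anti-affine homogeneous varieties birational to $X$.
\begin{enumerate}
\item The assignment $X_0\mapsto\PsAut(X_0)^\circ$ is an injection of $\mathcal H$ into the set of conjugacy classes of maximal connected algebraic subgroups of $\Bir(X)$.
\item The assignment $X_0\mapsto\PsAut(X_0)$ is an injection of $\mathcal H$ into the set of conjugacy classes of maximal algebraic subgroups of $\Bir(X)$.
\end{enumerate}
In both cases the image contains all the non-reductive classes.
\end{corollaryA}

The criterion is simplest for Fano varieties of Picard rank one, the case left aside in \cite{BFT}.

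\begin{corollaryA}\label{corD}
Let $X$ be a normal $\mathbb Q$-factorial projective variety of Picard rank one, and assume that $G=\Aut^\circ(X)$ satisfies $R_u(G)\neq1$. Then $G$ is a maximal connected algebraic subgroup of $\Bir(X)$ if and only if no prime divisor of $X$ is $G$-stable.
\end{corollaryA}

Our last result concerns the groups not covered by Theorem~\ref{thA}.

\begin{theoremA}\label{thE} \emph{(proved in \S\ref{ss:proofE})}
Let $G\ne1$ be a connected semisimple group with Weyl group $W$. For every $n>\dim G$, the group $\Bir(\P^n)$ contains infinitely many conjugacy classes of maximal connected algebraic subgroups isomorphic to $G$.

More precisely, let $\tilde Y$ be a non-uniruled variety of dimension $n-\dim G$ with a faithful action of $W$, such that $\tilde Y/W$ is rational. Then one can attach to $\tilde Y$ such a subgroup, whose conjugacy class determines $\tilde Y$ up to birational equivalence.
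\end{theoremA}

With $G=\SL_r$, every non-uniruled variety of positive dimension appears as an invariant of a maximal subgroup (Remark~\ref{rem:all}).

\subsection{Comparison with earlier work}
In Umemura's list, every group that is not isomorphic to $\PGL_2$ has an anti-affine dense orbit, and so comes from Corollary~\ref{corC}. These groups form countably many classes. For $n\ge4$ the non-reductive classes have moduli, which include those of all hypersurfaces of degree at least three in $\P^{n-3}$ (Example~\ref{ex:forms}). This is why Corollary~\ref{corC} does not take the form of a table. Maximal algebraic subgroups that need not be connected were classified for $n=2$ by Blanc \cite{Bla09}. For $X=C\times\P^2$ with $C$ an irrational curve, the maximal connected ones are described in \cite{FZ26}.

The only continuous family in Umemura's list comes from quadric fibrations over $\P^1$. Floris and Zikas \cite{FZ25} extended it to maximal subgroups $\SO_n\subset\Bir(\P^n)$, using the Sarkisov program. Theorem~\ref{thE} gives such families for all semisimple groups.

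Several of our arguments develop known ideas. Enlarging a group by translations along the fibres of an invariant fibration is the mechanism behind the examples of \cite{FZ23,FFZ,Kol24}. The subgroups $H$ for which $G/H$ is anti-affine are the \emph{epimorphic} subgroups of Bien and Borel \cite{BB92}. The finiteness in our second step was studied in \cite{BB92,BBK96} and established there in special cases. We know of no published proof in general, so we give one. It uses foliations of positive slope, as in the work of Miyaoka, Bogomolov--McQuillan and Campana--P\u aun (see \cite{CP19}). The proof of Theorem~\ref{thE} uses the fixed locus of a general stabiliser, following Luna and Richardson \cite{LR79}. Its last step is a homotopy argument of the kind used by Onishchik \cite{Oni94}.

\subsection{Content of the sections}
Section~\ref{s:prel} collects standard facts. Section~\ref{s:radical} carries out the first of the three steps. Section~\ref{s:anti} carries out the other two, and contains the proofs of Theorems~\ref{thA} and~\ref{thB} and of the two corollaries. Section~\ref{s:ss} proves Theorem~\ref{thE} and depends only on Section~\ref{s:prel}.

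\section{Preliminaries}\label{s:prel}

\noindent\textbf{Notation.}
Varieties are irreducible. Modules over an algebraic group are rational, that is, unions of finite-dimensional algebraic representations. The sections of a linearised vector bundle form such a module. The stabiliser of a point $x$ is denoted by $G_x$, and Lie algebras by gothic letters.

\subsection{Algebraic subgroups and their models}
An \emph{algebraic subgroup} of $\Bir(X)$ is the image of an algebraic group acting rationally on $X$; see \cite{Dem70} or \cite[\S2.3]{BFT}. We identify it with the algebraic group that acts faithfully. Inclusions between algebraic subgroups are then closed immersions.

By Weil's regularisation theorem, an algebraic subgroup $G$ has a smooth \emph{model}, that is, a variety birational to $X$ on which $G$ acts regularly (see \cite{Bri22}, which allows disconnected groups). The locus where an equivariant birational map is a local isomorphism is $G$-stable. Hence any two models share a $G$-stable dense open subset, and the dense orbit, if there is one, does not depend on the model. We regard $\Lie G$ as a Lie algebra of rational vector fields on $X$.

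\begin{lemma}\label{lem:lie}
Let $G_1,G_2\subseteq\Bir(X)$ be connected algebraic subgroups. If $\Lie G_1\subseteq\Lie G_2$, then $G_1\subseteq G_2$.
\end{lemma}
\begin{proof}
We may assume that $X$ is a model of $G_2$. A non-trivial subgroup of $G_2$ moves a general point. Hence, for $r$ large, a general point of $X^r$ has trivial stabiliser in $G_2$.

A $G_2$-invariant rational function on $X^{r+1}$ is killed by $\Lie G_1$, so it is $G_1$-invariant. These functions separate general $G_2$-orbits, by Rosenlicht's theorem. Thus for $g\in G_1$ and general $(x_0,\dots,x_r)$, there is $h\in G_2$ with $g(x_i)=hx_i$ for all $i$. The points $x_1,\dots,x_r$ determine $h$. Fixing them and letting $x_0$ vary gives $g=h$.
\end{proof}

\subsection{Homogeneous spaces of linear groups}
A connected linear algebraic group is generated by copies of $\G_a$ and $\G_m$. It therefore acts trivially on the Picard group of any smooth variety on which it acts.

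\begin{lemma}\label{lem:ample}
If $X=G/H$ with $G$ connected and linear, then $\omega_X^{-1}$ is ample.
\end{lemma}
\begin{proof}
The morphism $x\mapsto\fg_x$ from $X$ to a Grassmannian of $\fg$ pulls back the universal quotient bundle to $T_X$. It thus pulls back the Pl\"ucker bundle to $\omega_X^{-1}$. Its image is $G/N$, where $N=N_G(\fh)$. The map $G/H^\circ\to G/N$ is a torsor under the affine group $N/H^\circ$, so it is affine. Dividing by the finite group $H/H^\circ$, we see that $X\to G/N$ is affine. Ampleness is preserved by pull-back under affine morphisms.
\end{proof}

\section{Maximal subgroups with a unipotent radical}\label{s:radical}

\subsection{Existence of an anti-affine dense orbit}
In this section $G$ may be disconnected.

\begin{proposition}\label{prop:orbit}
Let $G\subseteq\Bir(X)$ be either a maximal algebraic subgroup or a maximal connected algebraic subgroup. If $R_u(G)\ne1$, then $G^\circ$ has a dense orbit, and this orbit is anti-affine.
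\end{proposition}

\begin{proof}
Take $X$ to be a smooth model of $G$. Let $B\subseteq\k(X)$ be the union of the algebras $\O(U)$, where $U$ runs over the $G$-stable dense open subsets. It is a $G$-module containing $\k(X)^G$. By Rosenlicht's theorem, it suffices to show that $B=\k$.

Let $V$ be minimal among the non-trivial closed normal subgroups of $G$ contained in $R_u(G)$. Then $V$ is commutative, so it is a vector group, and it is a simple $G$-module under conjugation.

\smallskip
\emph{We first show that $B^V=\k$.} Otherwise some $\O(U)^V$ is infinite-dimensional, and it contains a finite-dimensional $G$-submodule $E$ with $\dim E>\dim G$. An element $\varphi\in E\otimes V$ is a $V$-invariant morphism $U\to V$. Put $\tau_\varphi(x)=\varphi(x)\cdot x$. Then
\[
\tau_\varphi\tau_\psi=\tau_{\varphi+\psi}\quad\text{and}\quad g\tau_\varphi g^{-1}=\tau_{g\cdot\varphi}\quad(g\in G),
\]
so $(E\otimes V)\rtimes G$ acts on $U$. Its image in $\Bir(X)$ contains $G$, and is connected if $G$ is. By maximality, the image equals $G$. But its Lie algebra contains $E\cdot\xi$ for any $0\neq\xi\in\Lie V$, which contradicts $\dim E>\dim G$.

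\smallskip
\emph{Now assume that $B\ne\k$.} Let $B_1$ be the space of those $f\in B$ such that $\xi f\in\k$ for all $\xi\in\Lie V$. The unipotent group $V$ has a non-zero fixed vector in $B/\k$, so $B_1\ne\k$. The natural map $B_1\to V^*$ is $G$-equivariant, and its kernel is $B^V=\k$. As $V$ is simple, this map is surjective.

Choose $U$ with $B_1\subseteq\O(U)$. Evaluation gives an equivariant morphism $p$ from $U$ to the affine space $\A^r$ of linear forms on $B_1$ taking the value $1$ at $1$. Here $r=\dim V$. The group $G$ acts on $\A^r$ by affine transformations, and $V$ acts as the group of all translations. If $Z$ is a fibre of $p$, the action map $V\times Z\to U$ is thus an isomorphism. Hence $Z=U/V$ carries an action of $G$, and $U$ is equivariantly isomorphic to $\A^r\times Z$.

Let $\PGL_{r+1}\times G$ act on $\P^r\times Z$, each factor on the corresponding one. The image in $\Bir(X)$ contains $G$, and is connected if $G$ is, so it equals $G$. The group of translations $V$ is then normal in $\PGL_{r+1}$, which is absurd.
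\end{proof}

\section{Anti-affine homogeneous varieties}\label{s:anti}

\subsection{Slopes}\label{ss:slopes}
In this subsection $\k=\C$, the group $G$ is connected and linear, and $X=G/H$ is anti-affine of positive dimension. Although $X$ need not be complete, sheaves on it have a useful degree. Fix a smooth projective variety $\bar X$ containing $X$ as an open subset. It is unirational, so $\Pic(\bar X)$ is finitely generated and its numerically trivial elements are torsion.

\begin{lemma}\label{lem:degree}
There is a homomorphism $\deg\colon\Pic(X)\to\R$ such that $\deg\omega_X^{-1}>0$, and $\deg L\ge0$ whenever $H^0(X,L)\ne0$.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the convex cone in $\Pic(X)_\R$ generated by the line bundles with a non-zero section. Suppose that $\omega_X\in\mathcal C$. Then $\omega_X^{m}$ has a non-zero section for all sufficiently divisible $m>0$. Multiplying it by the sections of $\omega_X^{-m}$ gives non-constant regular functions, by Lemma~\ref{lem:ample}. This is impossible, so $\mathcal C\ne\Pic(X)_\R$.

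There is therefore a non-zero linear form $\deg$ that is non-negative on $\mathcal C$. Choose $L$ with $\deg L<0$. For $m$ large, $L\otimes\omega_X^{-m}$ has a non-zero section. Hence $\deg\omega_X^{-1}>0$.
\end{proof}

The \emph{slope} of a non-zero torsion-free coherent sheaf $E$ on $X$ is $\mu(E)=\deg(\det E)/\rk E$. Composing $\deg$ with the restriction $\Pic(\bar X)\to\Pic(X)$ gives a class $\alpha\in N_1(\bar X)_\R$ that is non-negative on effective divisors. This is a movable class in the sense of \cite{GKP16}. Sheaves and subsheaves on $X$ extend to $\bar X$, and $\mu(E)$ is the $\alpha$-slope of any torsion-free extension of $E$. The following results of \cite[\S2 and Theorem~4.2]{GKP16} therefore hold on $X$.
\begin{enumerate}
\item[(a)] The slopes of the subsheaves of $E$ attain a maximum $\mu_{\max}(E)$, and there is a largest subsheaf $\FF$ of this slope. It is saturated and semistable, and $\mu_{\max}(E/\FF)<\mu(\FF)$ if $\FF\ne E$.
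\item[(b)] Tensor products of semistable vector bundles are semistable. For any two vector bundles, $\mu_{\max}(E\otimes E')=\mu_{\max}(E)+\mu_{\max}(E')$.
\end{enumerate}

\begin{lemma}\label{lem:foliation}
There is an $H$-stable Lie subalgebra $\mathfrak f$ with $\fh\subsetneq\mathfrak f\subseteq\fg$ such that the subbundle $\FF=G\times^H(\mathfrak f/\fh)$ of $T_X$ is semistable of positive slope.
\end{lemma}
\begin{proof}
Let $\FF\subseteq T_X$ be given by (a). Its slope is at least $\mu(T_X)>0$. Since $G$ acts trivially on $\Pic(X)$, it preserves $\FF$. So $\FF$ is the subbundle associated with an $H$-stable subspace $\mathfrak f\supsetneq\fh$.

The Lie bracket induces an $\O_X$-linear map $\FF\otimes\FF\to T_X/\FF$. The source is semistable of slope $2\mu(\FF)$, while all non-zero subsheaves of the target have slope less than $\mu(\FF)$. The map is thus zero, which means that $\mathfrak f$ is a subalgebra.
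\end{proof}

\subsection{Finiteness of sections}

\begin{proposition}\label{prop:finite}
Let $G$ be a connected linear algebraic group, and let $X=G/H$ be anti-affine. Then $H^0(X,E)$ is finite-dimensional for every $G$-linearised vector bundle $E$.
\end{proposition}
\begin{proof}
Taking global sections commutes with field extensions, so we may assume that $\k=\C$. We use induction on $\dim X$, the case of a point being clear.

Take $\mathfrak f$ and $\FF$ as in Lemma~\ref{lem:foliation}. Let $F\subseteq G$ be the connected Lie subgroup with Lie algebra $\mathfrak f$; it need not be closed. Let $\Lambda$ be the germ at the base point $x$ of the leaf $Fx$. It is preserved by $H$, and its tangent space is $\FF_x$.

\smallskip
\emph{The restrictions to $\Lambda$ of the sections of $E$ form a finite-dimensional space.}
Let $V\subseteq H^0(X,E)$ be a finite-dimensional $G$-submodule. Let $V_j\subseteq V$ consist of the sections whose restriction to $\Lambda$ vanishes to order at least $j$ at $x$, and put $V_\infty=\bigcap_jV_j$. These subspaces are $H$-stable. Taking leading terms gives injections of $H$-modules
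\[
V_j/V_{j+1}\hookrightarrow\Sym^j\FF_x^*\otimes E_x.
\]
The vector bundle $E_j=G\times^H(V_j/V_{j+1})$ is thus a subsheaf of $(\FF^*)^{\otimes j}\otimes E$. Write $r_j=\rk E_j$, $\mu=\mu(\FF)$ and $\nu=\mu_{\max}(E)$. The bundle $\FF^*$ is semistable of slope $-\mu$, so (b) gives $\deg(\det E_j)\le r_j(\nu-j\mu)$.

Since $V$ is a $G$-module, the bundle $G\times^HV$ is trivial. Its quotient $G\times^H(V/V_\infty)$ is globally generated, so it has non-negative degree. Hence
\[
\sum_{j\ge0}r_j(\nu-j\mu)\ge0.
\]
Fix $j_0$ with $j_0\mu\ge|\nu|+1$. The inequality gives $\sum_{j\ge j_0}r_j\le|\nu|\sum_{j<j_0}r_j$, and so
\[
\dim V/V_\infty=\sum_{j\ge0}r_j\le(1+|\nu|)\sum_{j<j_0}\rk(\Sym^j\FF^*\otimes E).
\]
This bound does not depend on $V$, which proves the claim.

\smallskip
The Zariski closure $\bar F$ of $F$ is normalised by $H$. Put $H'=\bar FH$. The germ $\Lambda$ is Zariski dense in $H'/H$. Hence the image $M$ of the restriction map $H^0(X,E)\to H^0(H'/H,E)$ is a finite-dimensional $H'$-module. Sending $s$ to the function $g\mapsto(g^{-1}s)|_{H'/H}$ defines an injection
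\[
H^0(X,E)\hookrightarrow H^0(G/H',\,G\times^{H'}M).
\]
The variety $G/H'$ is anti-affine and has smaller dimension than $X$. The right-hand side is therefore finite-dimensional by induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thB}}\label{ss:proofB}
Write $X=G/H$ and $\fl=H^0(X,T_X)$. Every connected algebraic subgroup $G'\supseteq G$ has a model in which $X$ is the open $G$-orbit, so $\Lie G'\subseteq\fl$. By Lemma~\ref{lem:lie}, part \eqref{B1} follows once we find an algebraic subgroup of $\Bir(X)$ with Lie algebra $\fl$.

\smallskip
\emph{Assume first that $G$ is linear.}
Choose $m$ such that $\omega_X^{-m}$ is very ample (Lemma~\ref{lem:ample}). The space $V=H^0(X,\omega_X^{-m})$ is finite-dimensional by Proposition~\ref{prop:finite}. Let $\bar X$ be the closure of $X$ in $\P(V^*)$, and let $\Gamma\subseteq\PGL(V^*)$ be its stabiliser. The group $\Gamma$ acts faithfully on $\bar X$, because $\bar X$ is irreducible and spans $\P(V^*)$.

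Each $\xi\in\fl$ acts on $V$ by Lie derivative. It is therefore the restriction of a vector field on $\P(V^*)$ that is tangent to $\bar X$. In characteristic zero these vector fields form the Lie algebra of $\Gamma$. Thus $\Lie\Gamma=\fl$, and \eqref{B1} holds with $\hat G=\Gamma^\circ$.

Let $\hat X\supseteq X$ be the open orbit of $\hat G$ in $\bar X$. We claim that $\hat X\setminus X$ contains no prime divisor $D$ of $\hat X$. Indeed, some translate $gD$ would differ from $D$ and be linearly equivalent to it. This would give a non-constant regular function on $X$.

Denote by $\mathcal N$ the normaliser of $\hat G$ in $\Bir(X)$. Then
\[
\mathcal N\subseteq\Aut(\hat X)\subseteq\PsAut(X)\subseteq\Gamma\subseteq\mathcal N.
\]
The first inclusion holds because the domain of definition of an element of $\mathcal N$, viewed as a rational self-map of $\hat X$, is $\hat G$-stable. The second follows from the claim. The third holds because pseudo-automorphisms act on $V$, and the last one is clear. So the four groups coincide.

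Finally, let $G'\supseteq G$ be any algebraic subgroup and let $g\in G'$. Then $g\hat Gg^{-1}$ contains $g(G')^\circ g^{-1}=(G')^\circ$, which contains $G$. So $g\hat Gg^{-1}\subseteq\hat G$, and $G'\subseteq\mathcal N$. This proves \eqref{B2}.

\smallskip
\emph{Now let $G$ be arbitrary.}
We use the following structure results, for which see \cite[Chapters~1--2]{BSU13}. The stabiliser $H$ is affine. The group $G$ has a largest connected affine normal subgroup $G_\aff$, and $G/G_\aff$ is an abelian variety. There is a connected central subgroup $C$ with $\O(C)=\k$ and $G=C\cdot G_\aff$. Note that $C$ acts trivially on every $G$-module, in particular on $\fl$. It acts freely on $X$, since it is central and the action of $G$ is faithful and transitive.

Put $P=G_\aff H$, $Z=C\cap P$ and $F=P/H$. Then $A=G/P=C/Z$ is an abelian variety, and $X=C\times^ZF$ is fibred over $A$ with fibre $F$. The varieties $F$ and $F/Z=X/C$ are homogeneous under $G_\aff$, and the second one is anti-affine.

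The projection of an element of $\fl$ to the trivial bundle $T_A$ is a regular map $X\to\Lie A$, hence a constant. It follows that
\[
\fl=\Lie C+\fl_0,\qquad\text{where }\fl_0=H^0(F,T_F)^Z
\]
is the subalgebra of vertical fields.

Choose $m$ such that $L=\omega_F^{-m}$ is very ample, and a finite-dimensional $Z$-submodule $V_0\subseteq H^0(F,L)$ that embeds $F$. The bundle $V_0^*\otimes L$ descends to a $G_\aff$-linearised bundle on $F/Z$, whose space of sections is $\Hom_Z(V_0,H^0(F,L))$. This space is finite-dimensional by Proposition~\ref{prop:finite}. The sum $V$ of the images of its elements is therefore finite-dimensional. Moreover $V$ contains $V_0$, and it is stable under $Z$ and $\fl_0$.

Let $\bar F$ be the closure of $F$ in $\P(V^*)$. Then $\bar X=C\times^Z\bar F$ is a closed subvariety of a projective bundle over $A$, and it contains $X$ as an open subset. By construction every element of $\fl$ extends to $\bar X$. The Lie algebra of the algebraic group $\Aut^\circ(\bar X)$ consists of all global derivations of $\O_{\bar X}$ \cite{MO67}, so it equals $\fl$. \qed

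\subsection{Proofs of Theorem~\ref{thA} and of Corollaries~\ref{corC} and~\ref{corD}}\label{ss:proofA}

\begin{proof}[Proof of Theorem~\ref{thA}]
\eqref{A1}$\Rightarrow$\eqref{A3}: By Proposition~\ref{prop:orbit}, $G$ has an anti-affine dense orbit $X_0$. The group $\hat G$ of Theorem~\ref{thB} equals $G$ by maximality, so $\Lie G=H^0(X_0,T_{X_0})$.

\eqref{A3}$\Rightarrow$\eqref{A2}: No $G$-stable divisor meets $X_0$. A vector field as in \eqref{A2} is thus regular on $X_0$.

\eqref{A2}$\Rightarrow$\eqref{A1}: Let $G'\supseteq G$ be a connected algebraic subgroup. A model of $G'$ shares a $G$-stable dense open subset $U$ with $X$. The elements of $\Lie G'$ are regular on $U$, and the irreducible components of $X\setminus U$ are $G$-stable. So $\Lie G'=\Lie G$, and $G'=G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
The two groups attached to $X_0\in\mathcal H$ are maximal by Theorem~\ref{thB}. Their conjugacy classes depend only on the class of $X_0$. Conversely, either conjugacy class determines the dense orbit $\hat X_0$ up to isomorphism, and $\hat X_0$ is pseudo-isomorphic to $X_0$ by \S\ref{ss:proofB}. This gives injectivity.

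Let $G$ be non-reductive and maximal in either sense. By Proposition~\ref{prop:orbit}, $G^\circ$ has an anti-affine dense orbit $X_0$. Theorem~\ref{thB} gives $G\subseteq\PsAut(X_0)$. By maximality, $G$ is $\PsAut(X_0)^\circ$ in the first case and $\PsAut(X_0)$ in the second.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corD}]
A $G$-stable prime divisor is ample, so its complement is affine. If there is one, then $G$ has no anti-affine dense orbit, and $G$ is not maximal. If there is none, a vector field as in Theorem~\ref{thA}\eqref{A2} has no poles. It is then regular, since $X$ is normal, and so it lies in $\Lie\Aut^\circ(X)$.
\end{proof}

\begin{example}\label{ex:forms}
Let $n\ge4$ and $d\ge3$, and let $f\in\k[x_1,\dots,x_{n-2}]$ be a non-zero form of degree $d$. Consider the graded algebra
\[
R=\k[u,v,x_1,\dots,x_{n-2},p,q]/(uq-vp-f),
\]
where $p,q$ have degree $d-1$ and the other variables have degree $1$. Let $X_f\subset\Proj R$ be the open subset where $(u,v)\ne(0,0)$. The complement in $X_f$ of the prime divisor $u=0$ is $\A^n$. So $X_f$ is rational, and $\O(1)$ generates $\Pic(X_f)$. The hypersurface $\Spec R$ is smooth outside $u=v=0$, which has codimension two. Hence $R$ is normal and $R=\bigoplus_jH^0(X_f,\O(j))$. In particular $X_f$ is anti-affine, its pseudo-isomorphism class determines $R$, and $\PsAut(X_f)$ is the group of graded automorphisms of $R$ modulo $\G_m$.

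Put $Q=R_{d-1}/\Sym^{d-1}R_1$. The kernel of $R_1\otimes Q\to R_d/\Sym^dR_1$ is spanned by $u\otimes q-v\otimes p$. So the ideal $(u,v)$ is intrinsic, and $R$ determines the hypersurface $\{f=0\}\subset\P^{n-3}$ up to projective equivalence.

The following graded automorphisms together act transitively on $X_f$:
\begin{itemize}
\item the group $\SL_2$, acting simultaneously on $(u,v)$ and $(p,q)$;
\item the substitutions $x_i\mapsto x_i+a_iu+b_iv$, which change $f$ by an element of the ideal $(u,v)$ and so extend to $R$;
\item the maps $(p,q)\mapsto(p+uh,q+vh)$ with $h\in R_{d-2}$.
\end{itemize}
Those of the last kind lie in the kernel of the action on $R_1\oplus Q$, which is a normal unipotent subgroup. By Corollary~\ref{corC}, $\PsAut(X_f)^\circ$ is a non-reductive maximal connected algebraic subgroup of $\Bir(\P^n)$. Projectively inequivalent hypersurfaces give non-conjugate subgroups.
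\end{example}

\section{Semisimple maximal subgroups}\label{s:ss}

In this section $G\ne1$ is connected and semisimple, $T$ is a maximal torus, $N=N_G(T)$ and $W=N/T$. We will often use that $\fg^N=\ft^W=0$.

Fix a prime $\ell\equiv1\pmod{|W|}$, and let $H=T[\ell]$ be the $\ell$-torsion subgroup of $T$. We take $\ell$ so large that $H$ meets the centre of $G$ trivially, and that the roots and the trivial character have pairwise distinct restrictions to $H$. Then $T$ is the neutral component of the centraliser of $H$. Moreover, every $H$-stable subspace of $\fg$ is the sum of a subspace of $\ft$ and of some root spaces.

\subsection{Construction of the action}\label{ss:construction}
Let $\tilde Y$ be as in Theorem~\ref{thE}. After shrinking it, we may assume that $\tilde Y\to Y=\tilde Y/W$ is a $W$-torsor between smooth varieties. By Galois descent, the $\k(Y)$-space $(\k(\tilde Y)\otimes\ft)^W$ spans $\k(\tilde Y)\otimes\ft$, so it contains a regular element. Shrinking again, we get a $W$-equivariant morphism $\tau\colon\tilde Y\to\ft$ with regular values.

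The induced map $Y\to\ft/W$, followed by the Kostant section, is a morphism $\xi\colon Y\to\fg$. The element $\xi(y)$ is conjugate to $\tau(\tilde y)$ for each $\tilde y$ above $y$. Its centraliser $T_y$ is a maximal torus of $G$. These tori form a torus $\TT\subset Y\times G$ over $Y$, which splits over $\k(\tilde Y)$. Put
\[
X=(Y\times G)/\TT[\ell]=\{(y,gT_y[\ell])\}.
\]
The group $G$ acts on $X$ by left multiplication, and its orbits are the fibres of the smooth morphism $X\to Y$. All stabilisers are conjugate to $H$. The kernel of the action is a finite normal, hence central, subgroup of $G$ contained in $H$. So the action is faithful.

\begin{lemma}\label{lem:X}
The variety $X$ is rational. The fixed locus $S=X^H$ is an $N$-equivariant $T/H$-torsor over $\tilde Y$. In particular $S$ is irreducible. Moreover $G\cdot S=X$.
\end{lemma}
\begin{proof}
The $\ell$-th power map identifies $\TT/\TT[\ell]$ with $\TT$. Thus $Y\times G$ and $X$ are both $\TT$-torsors over $B=(Y\times G)/\TT$. In $H^1(\k(B),\TT)$, the class of the second is $\ell$ times the class of the first. This group is killed by $|W|$, by Hilbert's Theorem~90 and corestriction. As $\ell\equiv1\pmod{|W|}$, the two classes are equal. So $X$ is birational to $Y\times G$, which is rational.

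The point $(y,gT_y[\ell])$ is fixed by $H$ if and only if $gT_yg^{-1}=T$. This happens if and only if $\Ad(g)\xi(y)=\tau(\tilde y)$ for some $\tilde y$ above $y$, which is then unique. The pairs $(\tilde y,g)$ satisfying this equation form a $T$-torsor over $\tilde Y$, and $S$ is its quotient by $H$. Finally $S$ meets every fibre of $X\to Y$.
\end{proof}

\subsection{Maximality}

\begin{proposition}\label{prop:max}
The group $G$ is a maximal connected algebraic subgroup of $\Bir(X)$.
\end{proposition}

\begin{proof}
Assume that $G\subsetneq G'$ for a connected algebraic subgroup $G'$. All the data are defined over a countable subfield of $\k$, so we may take $\k=\C$. We choose $G'$ of the smallest possible dimension. It is linear, because $X$ is rational. After shrinking $Y$, we may view $X$ as a $G$-stable open subset of a smooth model $X'$ of $G'$. Every $G$-stable dense open subset of $X$ meets $S$. We will use several times that a morphism from an irreducible variety taking only countably many values is constant.

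\smallskip
\emph{Step 1: for general $x$, the orbit $Gx$ is open in $G'x$.}
The connected centraliser of $H$ in $G'$ preserves the component of $(X')^H$ containing $S$. It is generated by copies of $\G_a$ and $\G_m$. Since $\tilde Y$ is not uniruled, its general orbits are contracted by $S\to\tilde Y$. Hence $(\fg')^H\cdot x=\ft\cdot x$ for general $x\in S$.

The finite group $H$ acts trivially on $T_xX/\fg\cdot x$, which is a tangent space to $Y$. The equivariant map $\fg'\to T_xX/\fg\cdot x$ thus has the same image as its restriction to $(\fg')^H$, and this image is zero. So $\fg'\cdot x=\fg\cdot x$.

\smallskip
\emph{Step 2: families of intermediate subgroups.}
Suppose that to each point $x$ of a $G$-stable dense open subset we attach, equivariantly, a closed subgroup $M_x$ with $G_x\subseteq M_x\subseteq G$. Suppose also that $\Lie M_x$ depends algebraically on $x$. We claim that $M=M_x^\circ$ is the same for all general $x\in S$, is normalised by $N$, and is reductive.

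For $x\in S$ the space $\Lie M_x$ is $H$-stable. It is therefore the sum of some root spaces and of the Lie algebra of a subtorus of $T$. There are countably many such spaces, so $M$ is constant. It is normalised by $N$ because $S$ is $N$-stable. The Lie algebra of $R_u(M)$ is then an $N$-stable sum of root spaces. If it contained a root space, it would contain the opposite one, which is impossible. So $R_u(M)=1$.

\smallskip
\emph{Step 3: the group $G'$ is reductive.}
Otherwise $G'$ has a non-trivial normal vector subgroup $V$. We apply Step~2 to $M_x=G\cap VG'_x$, the stabiliser of $Vx$ in $G$. For general $x\in S$, the orbit $Vx$ is an affine space of dimension $d>0$. By Step~1, the subset $M_x\cdot x=Gx\cap Vx$ is open in it. So $\dim M=d$, and $M$ has an open orbit in $Vx$. The reductive group $M$ acts on $Vx$ by affine transformations, so it has a fixed point. This identifies $Vx$ with the $M$-module $V/V_x$.

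A basis of $\fm$ gives $d$ linear vector fields on this module. Their determinant is a non-zero form of degree $d$. As $M$ is unimodular, this form is semi-invariant, and it is invariant if the character $\chi_x=\det(V/V_x)$ of $M$ is trivial. But $M$ has an open orbit, so it has no non-constant invariant. Hence $\chi_x\ne1$.

The differential $d\chi_x\in\fm^*$ depends algebraically on $x$ and takes countably many values. It is thus constant, and so $N$-invariant. Since $N$ is reductive and $\fm^N\subseteq\fg^N=0$, we get $d\chi_x=0$. This is a contradiction.

\smallskip
\emph{Step 4: the general stabiliser $G'_x$ is reductive.}
By Borel and Tits \cite{BT71}, a closed subgroup of $G'$ with non-trivial unipotent radical lies in a proper parabolic subgroup canonically attached to it. Suppose that this applies to the stabiliser of the generic point of $X'$. We get a $G'$-equivariant rational map $x\mapsto P_x$ from $X'$ to a flag variety $G'/P$ of positive dimension.

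We apply Step~2 to $M_x=G\cap P_x$. By Step~1, $G$ has an open orbit $G/M_x$ in $G'/P$. Again by Step~1, for general $x\in S$ the set $M_x/H\simeq Gx\cap P_x\cdot x$ is open in the irreducible variety $P_x\cdot x$. It is thus connected, which means that $M_x=MH$.

So $x\mapsto P_x$ defines an $N$-equivariant rational map from $S$ to the fixed locus of $MH$ in $G/MH$. This locus is the group $N_G(MH)/MH$. As $S$ is irreducible, $N$ preserves one of its components. Therefore $N\subseteq N_G(MH)^\circ\cdot H$.

The connected group $N_G(MH)^\circ$ centralises the finite group $MH/M$. Its Lie algebra is thus contained in $\fm+\fg^H=\fm+\ft$. We conclude that $N\subseteq MT$. The connected reductive group $MT$ then has Weyl group $W$, so it has all the roots of $G$. This forces $M=G$, which contradicts $\dim G'/P>0$.

\smallskip
\emph{Step 5: for general $x$, we have $Gx=G'x$.}
This is a case of a theorem of Luna \cite{Lun72}; here is a direct argument. The trace form of a faithful representation of $G'$ is non-degenerate on $\fg'$ and on $\fg'_x$, by Steps~3 and~4. It induces a $G'$-invariant non-degenerate bilinear form on the tangent bundle of $G'x$. The Gram determinant of the vector fields given by a basis of $\fg$ is a $G$-invariant regular function on $G'x$. It is constant, because $Gx$ is dense, and it is non-zero at $x$. Hence every $G$-orbit in $G'x$ is open, and there is only one. From now on we shrink $Y$ so that the fibres of $X\to Y$ are $G'$-orbits.

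\smallskip
\emph{Step 6: the group $G'$ is semisimple.}
A central one-parameter subgroup $\lambda$ of $G'$ preserves $S$. It also preserves the connected components of the fibres of $S\to Y$, which are the $T$-orbits. It commutes with $T$, so it acts on each of these orbits through a cocharacter of $T/H$. This cocharacter is constant on $S$, hence $W$-invariant, hence trivial. So $\lambda$ acts trivially on $G\cdot S=X$, and $\lambda=1$.

\smallskip
\emph{Step 7: the contradiction.}
Let $x\in S$ be general and let $J=(G'_x)^\circ$. By Step~5 we have $\fg'=\fg\oplus\fj$, and the multiplication map $G\times J\to G'$ is a finite covering. The reductive group $J\ne1$ thus has finite fundamental group, so it is semisimple. The number $s(\cdot)$ of simple factors of a semisimple group is the rank of its third homotopy group. Therefore
\[
s(G')=s(G)+s(J)>s(G).
\]

By the choice of $G'$, the group $G$ is maximal among the proper connected closed subgroups of $G'$. Suppose that $\fg$ does not surject onto some simple factor of $\fg'$. By maximality, $\fg$ is then the sum of the other factors and of a non-zero semisimple subalgebra of this one. This contradicts $s(G')>s(G)$.

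So each simple factor of $\fg'$ is the isomorphic image of a simple factor of $\fg$, and two of them come from the same factor $\fs$. By maximality,
\[
\fg'=\fg_1\oplus\fs\oplus\fs\quad\text{and}\quad\fg=\fg_1\oplus\Delta,
\]
where $\Delta\subset\fs\oplus\fs$ is the diagonal. It follows that $\fj$ is simple of dimension $\dim\fs$, and that it projects isomorphically onto a complement of $\Delta$.

Each of the two projections $\fj\to\fs$ is zero or bijective. They are not both bijective, because every automorphism of $\fs$ has a non-zero fixed vector. After exchanging the two factors if necessary,
\[
\fj=\{(\varphi(a),a,0)\mid a\in\fs\}
\]
for a homomorphism $\varphi\colon\fs\to\fg_1$. The group $H\subseteq G'_x$ normalises $\fj$. It contains a non-central element $h$ of the simple factor of $G$ with Lie algebra $\Delta$. This gives $\varphi\circ\Ad(h)=\varphi$, so $\varphi$ is not injective, and $\varphi=0$.

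Thus $\fj$ is a non-zero ideal of $\fg'$. There are finitely many ideals, so one of them vanishes at all general points of $S$, and hence on $G\cdot S=X$. This contradicts the faithfulness of the action of $G'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thE}}\label{ss:proofE}
By Lemma~\ref{lem:X} and Proposition~\ref{prop:max}, each $\tilde Y$ gives a maximal connected algebraic subgroup of $\Bir(\P^n)$ isomorphic to $G$.

Suppose that $\tilde Y_1$ and $\tilde Y_2$ give conjugate subgroups. There is then a birational map $X_1\dashrightarrow X_2$ that is equivariant up to an automorphism $\theta$ of $G$. Composing with an element of $G$, we may assume that $\theta$ preserves $T$, and hence $H$. The map is an isomorphism between $G$-stable dense open subsets, so it restricts to a birational map $S_1\dashrightarrow S_2$. Dividing by $T$, we get a birational map $\tilde Y_1\dashrightarrow\tilde Y_2$. It is equivariant up to the automorphism of $W$ induced by $\theta$.

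It remains to find infinitely many birational classes of such varieties $\tilde Y$ in each dimension $m\ge1$. By the Riemann existence theorem, there are connected $W$-Galois covers $C\to\P^1$ of arbitrarily large genus. For $m=1$ we take $\tilde Y=C$.

For $m\ge2$ we pull back $C\to\P^1$ by a general pencil $\P^m\dashrightarrow\P^1$ of hypersurfaces of degree $m+1$. The resulting variety $\tilde Y$ is irreducible, and $\tilde Y/W$ is birational to $\P^m$. It is fibred over the irrational curve $C$, and its general fibres are smooth with trivial canonical class. So it is not uniruled. Its irregularity is at least the genus of $C$, so we obtain infinitely many birational classes. \qed

\begin{remark}\label{rem:all}
Let $Z$ be any non-uniruled projective variety of dimension $m\ge1$. A general linear projection $Z\to\P^m$ has some degree $r\ge2$, and its monodromy group is the symmetric group $\mathfrak S_r$. Its Galois closure $\tilde Y$ is not uniruled, so it defines a maximal connected algebraic subgroup $\SL_r\subset\Bir(\P^{m+r^2-1})$. The automorphisms of $\SL_r$ preserving $T$ induce inner automorphisms of $W=\mathfrak S_r$. The conjugacy class of this subgroup therefore determines the birational class of $\tilde Y/\mathfrak S_{r-1}$, which is that of $Z$.
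\end{remark}

\end{document}
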